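\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{pb}{Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\Wm}{\mathcal W_{\mathrm m}}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\lt}{(\!(t)\!)}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cmp}{\operatorname{cmp}}
\title{Algebraic loops and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The algebraic loop space of a complex variety $X$ is the space $X\lt$ of its points with values in Laurent series. When $X$ is a reductive group, it is classical that $X\lt$ has the homotopy type of the space of continuous loops in $X$. We determine all smooth projective varieties with this property: they are exactly the rationally connected ones. The comparison also holds for many open varieties, among them all simply connected flexible affine varieties.

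The proof constructs families of rational curves depending on a henselian parameter $\lambda$. Substituting $\lambda=\varepsilon t^M$ gives an approximation theorem for families of loops whose only pole is at $t=0$.
\end{abstract}

\section*{Introduction}

\subsection*{Context}

Hennion's thesis \cite{He} starts by asking which algebraic object should replace the space of smooth loops in a manifold. In dimension one there are two candidates. The first is the functor $A\mapsto X(A\lt)$, whose stackification is called $\LL^1_U(X)$ in \cite{He}. The second is its formal completion along the space of arcs, introduced by Kapranov and Vasserot \cite{KV}. The completion is the right object for chiral differential operators and Tate structures. It is however a nilpotent thickening of the arc space, so that for $X$ smooth its homotopy type is just that of $X$. If the topology of the free loop space $\Lambda X=C^0(S^1,X)$ is visible in algebraic geometry, it must be visible on the first candidate, which we denote by $X\lt$.

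For reductive groups this is so, by the theorem of Quillen and Garland--Raghunathan (see \cite{GR,PS}). That theorem is one of the reasons why the affine Grassmannian is so useful. Its proofs use the group structure, and the statement fails for general varieties: on a projective curve of positive genus, every algebraic loop is null-homotopic. We are led to ask for which varieties $X\lt$ really is the loop space.

\subsection*{In this paper}

Restricting convergent loops to a circle defines, in the homotopy category, a comparison map $\cmp_X\colon X\lt\to\Lambda X$ (see Definition~\ref{def-cmp}). For projective varieties we obtain a complete answer.

\begin{thmintro}[see Theorems~\ref{thm-equiv} and~\ref{thm-converse}]\label{intro-proj}
Let $X$ be a smooth connected complex projective variety. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is rationally connected.
\item[(ii)] The map $\cmp_X\colon X\lt\to\Lambda X$ is a weak homotopy equivalence.
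\item[(iii)] The map $\cmp_X$ is surjective on $\pi_0$ and on rational homology.
\end{enumerate}
\end{thmintro}

In particular, for every smooth Fano variety we get
\[
\pi_k(X\lt)\simeq\pi_k(X)\oplus\pi_{k+1}(X)\quad(k\ge1).
\]
By \cite{Jo,DGMS}, the rational cohomology of $X\lt$ is then the Hochschild homology of the graded algebra $H^*(X,\Q)$.

The implication (i)$\Rightarrow$(ii) is a case of a statement about open varieties. Recall that a map $c\colon\PP^1\to X$ is \emph{very free} if $c^*T_X$ is ample. Recall also that $X$ is \emph{algebraically elliptic} \cite{Gr} if there are a vector bundle $E$ on $X$ and a morphism $E\to X$ which is the identity on the zero section and whose restriction to each fibre is submersive at the origin. Flexible affine varieties are elliptic \cite{AFKKZ}.

\begin{thmintro}[see Theorem~\ref{thm-equiv}]\label{intro-open}
Let $X$ be a smooth connected quasi-projective variety. Assume that
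\begin{enumerate}
\item[(a)] every point of $X$ lies on a very free curve $\PP^1\to X$, or
\item[(b)] $X$ is algebraically elliptic.
\end{enumerate}
Then the homotopy fibre of $\cmp_X$ over a constant loop is weakly contractible. If $X$ is simply connected, then $\cmp_X$ is a weak homotopy equivalence.
\end{thmintro}

Let us place these results among earlier ones. The comparison of holomorphic and continuous spheres goes back to Segal \cite{Se} and Cohen--Jones--Segal \cite{CJS}. For rationally connected targets it is the subject of the recent preprint \cite{Stab}. Runge approximation by grafting rational curves is studied by Gournay \cite{Go}. Du, Guo and Xie \cite{DGX} prove approximation theorems for rationally connected fibrations, and An, Du, Guo, Wang and Xie \cite{ADGWX} prove that rationally connected projective manifolds are Oka. Hu and Wu \cite{HW} treat one-cycles on such varieties, a problem closely related to the effect of $\cmp_X$ on $\pi_1$. We claim no novelty for consequences of that kind. The free homotopy class of a single algebraic loop is studied in \cite{JKLT}. None of these results is used below.

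The difficulty specific to $X\lt$ is that a compact family of loops must have bounded pole order and may degenerate only at $t=0$. One cannot graft a rational curve at a point $t\ne0$ and then switch it off as the parameter moves. We deal with this in three steps.

First, we construct rational curves through the tautological point of $X$, with coefficients in a henselian ring of series in $\lambda$. They are smoothings of combs with Galois conjugate teeth, an idea of Koll\'ar \cite{Ko2}. We weight the teeth so that the germ of the curve stays regular where some of them degenerate. This step may overlap with constructions in \cite{DGX}.

Second, we substitute $\lambda=\varepsilon t^M$. This element is as small as we like $t$-adically, but has fixed size on the unit circle. Our curves then play the role of the sprays in the homotopy approximation theorems of Gromov \cite{Gr} and Forstneri\v c \cite{Fo}, with a step size independent of the pole order.

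Third, a loop which is almost constant on the circle is corrected to a polynomial in $t^{-1}$, and such a loop contracts by rescaling $t$.

\subsection*{Techniques and conventions}

Varieties are complex and irreducible, and carry their classical topology. Banach algebras are commutative and unital. The norm of a vector is the maximum of the norms of its entries. Derived structures do not change the underlying spaces and will play no role.

\subsection*{Outline}

Section~\ref{sec-prelim} defines the comparison map and collects some estimates. Sprays are constructed in Section~\ref{sec-sprays}. We prove Theorem~\ref{intro-open} in Section~\ref{sec-approx} and finish the proof of Theorem~\ref{intro-proj} in Section~\ref{sec-converse}. The last section lists some open problems.

\section{Preliminaries}\label{sec-prelim}

Let $X$ be smooth and quasi-projective. A \emph{Jouanolou model} of $X$ is a torsor $p\colon Y\to X$ under a vector bundle, with $Y$ affine. Such models exist \cite{Jou}. We fix one, with a closed embedding $Y\subset\A^n$ and generators $F=(F_1,F_2,\dots)$ of its ideal $I$. We set $R=\Oo(Y)$ and $d=\dim Y$, and we denote by $y\in Y(R)$ the tautological point.

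\subsection{Loop spaces}

Let $W=\{\sum a_kt^k:\sum_{k\in\mathbb Z}|a_k|<\infty\}$ be the Wiener algebra, and let $W_+$ be the subalgebra of series with $k\ge0$.

\begin{df}
The spaces of \emph{formal} and of \emph{meromorphic} loops in $Y$ are
\[
\LL Y=\operatorname*{colim}_N\,\{f\in t^{-N}\C[[t]]^n: F(f)=0\},\qquad
\MM Y=\operatorname*{colim}_N\,\{f\in t^{-N}W_+^n: F(f)=0\}.
\]
Here $\C[[t]]$ has the product topology and $W_+$ the norm topology. We set $X\lt=\LL Y$.
\end{df}

\begin{rmq}
For any algebra $A$, the map $Y(A\lt)\to X(A\lt)$ is surjective and its fibres are affine spaces, since $\Spec A\lt$ is affine. This is why the ind-scheme of loops in $Y$ is the natural model for the loop functor of $X$. If $Y'$ is a second Jouanolou model, then $Y\times_XY'$ is a vector bundle over both $Y$ and $Y'$. Scaling its fibres shows that all our loop spaces, and the maps between them, are independent of $Y$ up to homotopy. For $X$ affine one may take $Y=X$.
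\end{rmq}

We need families of loops. Let $Q$ be a finite polyhedron and let $l\ge0$. Let $\W$ be the Banach algebra of continuous maps from $Q$ to the algebra of absolutely summable series
\[
\sum_{k\in\mathbb Z,\ \alpha\in\mathbb N^l}a_{k\alpha}t^k\eta^\alpha,\qquad \eta=(\eta_1,\dots,\eta_l).
\]
Let $\W_+$ and $\W_-$ be the closed subalgebras defined by $k\ge0$ and by $k\le0$. Put $\Wm=\W_+[t^{-1}]$. This is a dense subalgebra of $\W$, and multiplication by $t$ is an isometry of $\W$.

A \emph{meromorphic path} is a path in $Y(\W)$ contained in $t^{-N}\W_+^n$ for some $N$. A compact subset of $\LL Y$ or $\MM Y$ has bounded pole order. Hence for $l=0$, points of $Y(\Wm)$ are maps $Q\to\MM Y$, and meromorphic paths are homotopies between them.

\subsection{Newton's method}

\begin{lem}\label{newton}
There are a polynomial map $\Psi\colon\A^n\to\A^n$, equal to the identity on $Y$, and constants $c>0$ and $\nu\ge\deg F$ with the following properties.
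\begin{enumerate}
\item[(i)] Let $B$ be a Banach algebra, $r\ge1$, and $f\in B^n$ with $\|f\|\le r$ and $\|F(f)\|\le cr^{-\nu}$. Then the iterates $\Psi^j(f)$ converge, uniformly in $f$, to a point $\rho(f)\in Y(B)$, and $\|\rho(f)-f\|\le c^{-1}r^\nu\|F(f)\|$.
\item[(ii)] Let $A$ be an algebra, $N\ge1$, and $f\in t^{-N}A[[t]]^n$ with $F(f)\equiv0\bmod t^{\nu N+1}$. Then the iterates stay in $t^{-N}A[[t]]^n$ and converge $t$-adically, uniformly in $f$, to a point $\rho(f)\in Y(A\lt)$.
\end{enumerate}
\end{lem}

\begin{proof}
As $Y$ is smooth, the map $\Oo(\A^n)/I^2\to R$ has an algebra section. Lifting it gives $\Psi$ with $\Psi\equiv\mathrm{id}\bmod I$ and $\Psi^*I\subset I^2$. Thus $\Psi(f)-f$ is linear in $F(f)$ and $F(\Psi(f))$ is quadratic in $F(f)$, with polynomial coefficients. Let $\nu$ bound the degrees of these coefficients and of $F$.

In (i), as long as the iterates have norm at most $2r$, each step moves the point by at most $Cr^\nu\|F\|$ and replaces $\|F\|$ by at most $Cr^\nu\|F\|^2$. For $c$ small, $\|F\|$ is halved at each step and the total displacement is at most $1$. In (ii), the order of $F$ increases at each step, and each correction has order at least $\operatorname{ord}F-\nu N\geq 1$.
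\end{proof}

Two nearby points $f,f'$ of a bounded subset of $Y(\W)$ are therefore joined by the path $\rho((1-\sigma)f+\sigma f')$. In particular, \emph{sufficiently close paths in $Y(\W)$ with the same ends are homotopic relative to their ends}.

\begin{lem}\label{two-equiv}
The maps $\MM Y\to\LL Y$ and $Y(W)\to\Lambda Y$ are weak equivalences.
\end{lem}

\begin{proof}
Let $P$ be a closed ball and let $f\colon P\to\LL Y$ be a map whose restriction to $\partial P$ comes from a map to $\MM Y$. Let $N\geq 1$ bound the pole order and take $M>2\nu N+1$. Let $f^{[M]}$ be the truncation of $f$ modulo $t^M$, and put $f_\sigma=(1-\sigma)f+\sigma f^{[M]}$. Then $F(f_\sigma)\equiv0\bmod t^{M-\nu N}$, so $\rho(f_\sigma)$ is a homotopy in $\LL Y$.

Over $\partial P\times[0,1]\cup P\times\{1\}$, the family $f_\sigma$ is continuous with values in $t^{-N}W_+^n$. There we have, for $0<\kappa\le1$,
\[
\|f_\sigma(\kappa t)\|\le C\kappa^{-N},\qquad \|F(f_\sigma)(\kappa t)\|\le C\kappa^{M-\nu N}.
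\]
For $\kappa$ small, Lemma~\ref{newton}(i) applies as well. So we may first dilate $t$ to $\kappa t$ and then let $\sigma$ go from $0$ to $1$. This deforms $f$ into $\MM Y$, through maps sending $\partial P$ continuously to $\MM Y$. The first claim follows.

For the second, $\rho$ is a holomorphic retraction onto $Y$ of an open neighbourhood $T\subset\C^n$. By the holomorphic functional calculus in $W$, the map $Y(W)\to\Lambda Y$ is a retract of the map $W^n\cap\Lambda T\to\Lambda T$. The latter is a weak equivalence: a compact family can be deformed linearly to its Fej\'er mean of large order, and this deformation preserves $W^n$.
\end{proof}

\begin{df}\label{def-cmp}
The comparison map $\cmp_X$ is the composite
\[
X\lt=\LL Y\xleftarrow{\ \sim\ }\MM Y\longrightarrow Y(W)\xrightarrow{\ \sim\ }\Lambda Y\xrightarrow{\ \sim\ }\Lambda X .
\]
\end{df}

\subsection{Henselian series}

Let $R^h\subset R[[\lambda]]$ be the henselisation of $R[\lambda]$ along $(\lambda)$. We will use Artin approximation for this pair \cite[Tag 0AH5]{St}: a solution in $R[[\lambda]]$ of finitely many polynomial equations over $R^h$ is congruent, modulo any given power of $\lambda$, to a solution in $R^h$. For $a=\sum a_j\lambda^j$ we write $a(f,\mu)=\sum a_j(f)\mu^j$.

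\begin{lem}\label{substitute}
Let $R_1\subset R^h$ be a finitely generated subalgebra containing $R[\lambda]$, and let $r\ge1$. There is $\varepsilon_1>0$ such that the following holds for any Banach algebra $B$, any $f\in Y(B)$ with $\|f\|\le r$, and any $\mu\in B$ with $\|\mu\|\le\varepsilon_1$.
\begin{enumerate}
\item[(i)] The map $a\mapsto a(f,\mu)$ is a well defined homomorphism $R_1\to B$. Moreover $\|a(f,\mu)-a_0(f)\|\le C\|\mu\|$, where $C$ depends only on $a$ and $r$.
\item[(ii)] Suppose that $B=\W$, $f\in Y(\Wm)$ and $\mu=\varepsilon t^M$. For $M$ large the homomorphism takes values in $\Wm$. For each $a$, the $t$-adic order of $a(f,\mu)-a_0(f)$ tends to infinity with $M$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $R_1$ lies in the image of an \'etale $R[\lambda]$-algebra $R'$ with $R'/\lambda R'=R$. We can generate $R'$ over $R[\lambda]$ by elements $z_1,z_2,\dots$ of $\lambda R'$. They then satisfy a system $z=\lambda G(y,\lambda,z)$ with $G$ polynomial.

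Solve this system recursively. The coefficient of $\lambda^j$ in $z$ is a polynomial in $y$ of degree at most $j\deg G$. Replacing the coefficients of $G$ by their absolute values and $y$ by $(1,\dots,1)$ gives a majorant, which converges by the implicit function theorem.

Hence there is $C$ such that, for each generator $a$ of $R_1$, the coefficient $a_j$ is represented by a polynomial of degree at most $C(j+1)$ whose coefficients have absolute sum at most $C^{j+1}$. This gives absolute convergence and (i). If $f$ has pole order at most $N$, then $a_j(f)\mu^j$ has order at least $Mj-CN(j+1)$. This gives (ii).
\end{proof}

\section{Sprays with a henselian parameter}\label{sec-sprays}

\begin{df}
Let $A$ be $R^h$ or $R[[\lambda]]$. A \emph{spray} over $A$ consists of a nonzero element $g\in A$, a polynomial $D\in A[\xi]$ with $D(0)=1$, and a point
\[
s=y+\lambda\xi\,\frac UD\in Y(A[\xi,D^{-1}]),\qquad U\in A[\xi]^n,
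\]
such that $p\circ s$ extends to a morphism from the open set $\{D\ne0\}\cup\{g\ne0\}\subset\Spec A[\xi]$ to $X$. Its \emph{velocity} is the vector field $\theta=U|_{\lambda=\xi=0}$ on $Y$.
\end{df}

A spray is thus a family of curves which is regular near $\xi=0$ at every point of $Y$, and whose generic member is an affine line in $X$. Indeterminacy is allowed along $\{g=D=0\}$. The goal of this section is the following.

\begin{thm}\label{thm-sprays}
Under either assumption of Theorem~\ref{intro-open}, there are finitely many sprays over $R^h$ whose velocities generate the tangent bundle of $Y$.
\end{thm}

\subsection{Smoothing a weighted comb}

\begin{prop}\label{comb}
Let $\pi\colon Z\to Y$ be \'etale, with $Z$ an affine variety, and let $z_0\in Z$ lie over $y_0$. Let $c\colon Z\times\PP^1\dashrightarrow Y$ be a rational map which is regular along $Z\times\{0\}$. Assume that $c(z,0)=\pi(z)$ and that $p\circ c$ is a morphism. Then there is a spray over $R[[\lambda]]$ whose velocity at $y_0$ is a nonzero multiple of $\partial_uc(z_0,0)$, where $u$ is the coordinate on $\PP^1$.
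\end{prop}

\begin{proof}
\emph{Step 1: coordinates and weights.} Choose $x=(x_1,\dots,x_d)\in R^d$ and $e\in R$, with $e(y_0)\ne0$, such that $x$ is \'etale on $\{e\ne0\}$. The Taylor expansion of the tautological point in these coordinates is a series $y(x+w)$ in $w=(w_1,\dots,w_d)$. The pole order of its coefficients along $e=0$ grows at most linearly. After replacing $e$ by a power, $y(x+ew)$ therefore has coefficients in $R$.

Let $S$ be the normalisation of $R$ in $\C(Z)$, so that $Z$ is open in $\Spec S$. Choose $h\in eS$ with $h(z_0)\ne0$, vanishing outside $Z$ and at all other points over $y_0$. Shrink $Z$ to $\{h\ne0\}$. The functions $x$ are \'etale coordinates on $Z$, and we write $z+w$ for the formal translate of a point $z$. Expand
\[
x(c(z+w,u))=x(z)+w+\sum_{j\ge1,\ \alpha}c_{j\alpha}(z)\,w^\alpha u^j .
\]
The function $x\circ c$ is a quotient of elements of $S[h^{-1}][u]$ whose denominator has constant term $1$. The derivations $\partial/\partial x_i$ send $S$ into $h^{-m}S$ for some $m$. So $c_{j\alpha}$ has a pole of order $O(j+|\alpha|)$. After replacing $h$ by a power, we have $h^{j+|\alpha|}c_{j\alpha}\in S^d$. Therefore
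\begin{equation}\label{tooth}
x(c(z+hw,h^2u))=x(z)+hw+h\,\Gamma(w,u),\qquad \Gamma\in uS[[w,u]]^d,
\end{equation}
and the coefficient of $u$ in $\Gamma(0,u)$ is $hv$, where $v=c_{1,0}$.

Choose a primitive element $b\in hS$ of $\C(Z)/\C(Y)$ with $b(z_0)\ne0$. Let $P$ be its minimal polynomial, of degree $k$, and put $\delta=bP'(b)$. Since $\pi$ is \'etale at $z_0$ and $b$ vanishes on the rest of the fibre, we have $\delta(z_0)=b(z_0)^k\ne0$.

Let $L$ be a Galois closure of $\C(Z)/\C(Y)$ and let $\bar S$ be the normalisation of $R$ in $L$. An index $i\in\{1,\dots,k\}$ will denote conjugation by the $i$-th embedding of $\C(Z)$ in $L$. Thus the $b_i$ are distinct and nonzero, and
\[
\delta_i=b_i\prod_{j\ne i}(b_i-b_j).
\]

\emph{Step 2: a Cousin problem.} On a projective line with coordinate $\zeta$, we will attach the $i$-th conjugate of $c$ at $\zeta=b_i$. Put
\[
\tau_i=\frac{\zeta-b_i}{\delta_i},\qquad
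\Oo_i=\bar S[\tau_i]\Big[\Big(1+\frac{\delta_i}{b_i-b_j}\tau_i\Big)^{-1}: j\ne i\Big]\subset L(\zeta).
\]
The inverted elements are congruent to $1$ modulo $\tau_i$. Hence
\[
\Oo_i[\tau_i^{-1}]=\Oo_i\oplus\tau_i^{-1}\bar S[\tau_i^{-1}].
\]
At $\zeta=0$ the function $\tau_j^{-1}$ takes the value $-\delta_j/b_j\in\bar S$. For $j\ne i$ we have
\begin{equation}\label{tail}
\tau_j^{-1}=\frac{\delta_j}{\zeta-b_j}\in\Oo_i,\qquad
\tau_j^{-1}-\tau_j^{-1}|_{\zeta=0}=\frac{\delta_j\,\zeta}{b_j(\zeta-b_j)}\in h_i\Oo_i .
\end{equation}
Indeed, $b_j(b_i-b_j)$ divides $\delta_j$, and $h_i$ divides $\zeta=b_i+\delta_i\tau_i$.

Our unknowns are series $\mathbf w_i\in\lambda\Oo_i[[\lambda]]^d$. Write $\Gamma_i(\mathbf w_i,\lambda/\tau_i)=\Gamma_i^++\Gamma_i^-$ according to the above direct sum, coefficientwise in $\lambda$. Set
\[
T_i=h_i\big(\Gamma_i^--\Gamma_i^-|_{\zeta=0}\big),\qquad\varphi=\sum_iT_i .
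\]
We want
\begin{equation}\label{match}
\varphi=h_i\mathbf w_i+h_i\Gamma_i(\mathbf w_i,\lambda/\tau_i)\qquad\text{for all }i.
\end{equation}
This is equivalent to
\[
\mathbf w_i=-\Gamma_i^+-\Gamma_i^-|_{\zeta=0}+h_i^{-1}\sum_{j\ne i}T_j .
\]
By \eqref{tail}, the right hand side lies in $\lambda\Oo_i[[\lambda]]^d$. As $\Gamma$ is divisible by $u$, its class modulo $\lambda^{m+1}$ depends only on the unknowns modulo $\lambda^m$. So there is a unique solution. By uniqueness, $\varphi$ is Galois invariant.

Now expand at $\zeta=\infty$, in the variable $\xi=1/\zeta$. We have $\tau_i^{-1}=\delta_i\xi/(1-b_i\xi)$ and $h_i\in e\bar S$. Taking invariants gives $\varphi\in\lambda eR[[\lambda,\xi]]^d$. Consequently
\[
\tilde s=y(x+\varphi)\in Y(R[[\lambda,\xi]]),\qquad\tilde s\equiv y\bmod\lambda .
\]
The coefficient of $\lambda\xi$ in $\varphi$ is the trace $\sum_ih_i^2\delta_iv_i$. The element $h^2\delta v=(h\delta)(hv)$ of $S^d$ vanishes at all points over $y_0$ except $z_0$. So this trace takes at $y_0$ the value $h(z_0)^2\delta(z_0)v(z_0)$, a nonzero multiple of $v(z_0)$.

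\emph{Step 3: rationality.} Let $\bar Y$ be the closure of $Y$ in $X\times\PP^n$. It is proper over $X$, so the indeterminacy locus of $c\colon Z\times\PP^1\dashrightarrow\bar Y$ has codimension at least $2$. Hence $c$ is a morphism on $Z^\circ\times\PP^1$ for a dense open $Z^\circ\subset Z$. The $k$ embeddings define points $z_i\in Z^\circ(L)$.

Let $\mathcal C$ be the blow-up of $\PP^1_{L[[\lambda]]}$ at the points $(\zeta,\lambda)=(b_i,0)$. Its $\lambda$-adic completion is covered by the following open sets, on each of which we define a map to $\bar Y$.
\begin{itemize}
\item On the preimage of $\PP^1\smallsetminus\{b_1,\dots,b_k\}$, we take $y(x+\varphi)$.
\item On the preimage of $\A^1\smallsetminus\{b_j:j\ne i\}$, the ratio $\lambda/\tau_i$ is a morphism to $\PP^1$. We take $c(z_i+h_i\mathbf w_i,\,h_i^2\lambda/\tau_i)$.
\end{itemize}
On the overlaps, these maps are congruent to $y$ modulo $\lambda$, and they have the same \'etale coordinates by \eqref{tooth} and \eqref{match}. So they glue.

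Since $\mathcal C$ is proper, the resulting formal morphism is algebraic \cite[5.4.1]{EGA}. Its generic fibre is a morphism $\PP^1_{L(\!(\lambda)\!)}\to\bar Y$ whose expansion at $\xi=0$ is $\tilde s$. The entries of $\tilde s$ are therefore rational functions of $\xi$, and $p\circ\tilde s$ extends to a morphism $\PP^1\to X$. Both properties descend from $L(\!(\lambda)\!)$ to the fraction field $K$ of $R[[\lambda]]$. For the first, note that rationality of a series is the solvability of a linear system in the coefficients of a denominator.

\emph{Step 4: normalisation.} The point $\tilde s|_{\xi=0}$ defines a continuous $\C[[\lambda]]$-automorphism of $R[[\lambda]]$, congruent to the identity modulo $\lambda$. Apply its inverse to the coefficients of $\tilde s$ and call the result $s$. Then $s-y$ is divisible by $\lambda\xi$, the coefficient of $\lambda\xi$ is unchanged, and the conclusions of Step 3 still hold.

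Let $D\in K[\xi]$ be the least common denominator of the entries of $s$, with $D(0)=1$. For the valuation of any height one prime of $R[[\lambda]]$, these entries have integral coefficients, so they converge on the open unit disc. The inverses of the roots of $D$ are thus integral for this valuation. As $R[[\lambda]]$ is noetherian and normal, we get $D\in R[[\lambda]][\xi]$. Hence $s$ has the required form. Finally, the morphism $p\circ s\colon\A^1_K\to X$ is defined over $R[[\lambda]][g^{-1}]$ for some $g\ne0$.
\end{proof}

\subsection{Existence of sprays}

The pullback to $Y$ of the vector bundle acting on $Y$ is a direct summand of a trivial bundle $\Oo_Y^{n'}$. Translation and subtraction therefore give morphisms
\begin{equation}\label{translate}
\mathsf t\colon Y\times\A^{n'}\to Y,\qquad \mathsf d\colon Y\times_XY\to\A^{n'},\qquad
\mathsf t(y',\mathsf d(y',y''))=y''.
\end{equation}

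\begin{proof}[Proof (of Theorem~\ref{thm-sprays})]
By quasi-compactness, it suffices to span the tangent space at a given point $y_0$.

Assume (a). For a very free curve $c$ we have $H^1(c^*T_X(-2))=0$. So the scheme of very free curves is smooth over the tangent bundle of $X$, through the map $c\mapsto(c(0),c'(0))$. In particular, the velocities of very free curves with $c(0)=p(y_0)$ span $T_{p(y_0)}X$.

Trivialise the torsor $Y$ near $p(y_0)$ and consider the rational curves $u\mapsto(c(u),a+ua')$ in $Y$, where $a$ and $a'$ are vectors. Their family is smooth over $Y$ by evaluation at $u=0$, and the velocities of its members through $y_0$ span $T_{y_0}Y$. Through any such member there is an \'etale multisection, to which Proposition~\ref{comb} applies.

We obtain sprays over $R[[\lambda]]$. The data $g$, $D$, $U$ and the extension of $p\circ s$ are of finite presentation, so they are defined over a finitely presented $R^h$-algebra mapping to $R[[\lambda]]$. Artin approximation to high order yields sprays over $R^h$, with $g$ still nonzero and with the same velocities.

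Assume (b). The pullback of $E$ to $Y$ is globally generated. This gives morphisms $Y\times\A^1\to X$, equal to $p$ on $Y\times\{0\}$, whose velocities span $p^*T_X$. Since $Y\times\A^1$ is affine, they lift to morphisms to $Y$ equal to the identity on $Y\times\{0\}$. Add to these the restrictions of $\mathsf t$ to the coordinate axes. We get polynomial maps $s_i(y,\xi)$ whose velocities span $T_Y$. The maps $s_i(y,\lambda\xi)$ are then sprays with $D=g=1$.
\end{proof}

\section{Approximation of loops}\label{sec-approx}

In this section we prove the following statement. By Definition~\ref{def-cmp}, it implies Theorem~\ref{intro-open}.

\begin{thm}\label{thm-equiv}
Under either assumption of Theorem~\ref{intro-open}, the homotopy fibre of $\MM Y\to Y(W)$ over a constant loop is weakly contractible.
\end{thm}

Fix sprays as in Theorem~\ref{thm-sprays}, with velocities $\theta_1,\dots,\theta_m$. For each of them write $g=\lambda^kg'$, where $g'\in R^h$ has nonzero constant term $g'_0\in R$. Let $\Sigma\subsetneq Y$ be the union of the zero sets of the $g'_0$, and choose a base point $o\in Y\smallsetminus\Sigma$. Let $R_1\subset R^h$ be a finitely generated subalgebra containing $R[\lambda]$ and the $g'$, over which all the sprays are defined, including the extensions of $p\circ s$.

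\subsection{Moving a loop along a spray}

The point of the next lemma is that its constants do not depend on the pole order of $f$.

\begin{lem}\label{step}
For every $r\ge1$ there are $\varepsilon_0,C>0$ with the following property. Let $\theta$ be one of the $\theta_i$, let $0<\varepsilon\le\varepsilon_0$ and let $\delta>0$. Let $f\in Y(\Wm)$ and $a\in\W$ satisfy $\|f\|\le r$ and $\|a\|\le\varepsilon^2$. If $l>0$, assume also that $\|f-o\|\le\varepsilon_0$. Then there is a meromorphic path, staying within $C\|a\|+\delta$ of $f$, from $f$ to a point $f'$ such that
\[
\|f'-f-a\,\theta(f)\|\le C\varepsilon\|a\|+\delta .
\]
\end{lem}

\begin{proof}
Let $(s,D,g)$ be the corresponding spray, and write $D=1+\sum_{j\ge1}D_j\xi^j$. We take $\varepsilon_0$ small enough for Lemma~\ref{substitute} to apply with the bound $r+2$ and $\|\mu\|\le2\varepsilon_0$.

\emph{Step 1: preparation when $l=0$.} We may first move $f$ along an arbitrarily short meromorphic path. We use this to arrange that, for every $q\in Q$, the loop $f_q$ is holomorphic near the unit circle and $g'_0(f_q)$ is not identically zero.

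Pick distinct points $t_1,\dots,t_j$ of the circle, with $2j>\dim Q$. By general position, the map $q\mapsto(f_q(t_i))_i$ from $Q$ to $Y^j$ can be approximated by a map avoiding $\Sigma^j$. Interpolate the difference by $v=t^K\cdot(\text{a polynomial of degree}<j)$. The norm of $v$ is small, uniformly in $K$. For $K$ large, both parts of Lemma~\ref{newton} apply to $f+\sigma v$. Thus $\rho(f+\sigma v)$ is a short meromorphic path, and it ends at a family in which no loop is contained in $\Sigma$. We then dilate $t$ to $\kappa t$, with $\kappa<1$ close to $1$.

\emph{Step 2: substitution.} Put $\lambda=\varepsilon t^M$ with $M$ large. Lemma~\ref{substitute} gives a homomorphism $R_1\to\Wm$, and we keep the names $g,D_j,U$ for the images. The norms of the $D_j$ and of the coefficients of $U$ are bounded in terms of $r$. So if $\varepsilon_0$ is small, every $\xi\in\W$ with $\|\xi\|\le2\varepsilon$ satisfies
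\begin{equation}\label{estimate}
\sum_j\|D_j\|(2\varepsilon)^j\le\tfrac12,\qquad
\|s(\xi)-f-\lambda\xi\,\theta(f)\|\le C\varepsilon\|\lambda\xi\| .
\end{equation}
We would like to use $\xi_*=a/\lambda$, which has norm at most $\varepsilon$. It need not be meromorphic, and a meromorphic approximation of it might hit the indeterminacy locus of the spray.

\emph{Step 3: avoiding the indeterminacy.} Let $\W'$ be the algebra $\W$ associated with $Q\times[0,1]$, and let $\sigma$ be the coordinate on $[0,1]$. We claim that there is $\xi\in\Wm$, arbitrarily close to $\xi_*$, such that $D(\sigma\xi)$ and $g$ generate the unit ideal of $\Wm'$.

If $l>0$, then $g'=g'_0(o)+O(\varepsilon_0)$. So $g$ is invertible in $\W$ when $\varepsilon_0$ is small. Take $\xi=g\xi_1$, where $\xi_1\in\Wm$ is close to $\xi_*/g$. Then $D(\sigma\xi)\equiv1\bmod g$.

Let now $l=0$. The order at $t=0$ of $g'_0(f_q)$ is bounded above on $Q$. By Lemma~\ref{substitute}(ii), for $M$ large none of the functions $g_q$ is identically zero. Choose $N$ such that $\gamma=t^Ng$ and all the $t^ND_j$ lie in $\W_+$. Each $\gamma_q$ is holomorphic near the closed unit disc $\bar\Delta$, so it has finitely many zeros there.

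Fix a small $\delta_1>0$. For $q\in Q$, consider the following conditions on a polynomial $\beta$ and a Laurent polynomial $\xi_1$:
\begin{enumerate}
\item[(1)] $\|t^N\beta+\gamma_q\xi_1-\xi_{*,q}\|<\delta_1$;
\item[(2)] $\sum_j|D_{j,q}\,t^{Nj}\beta^j|<1$ at every zero of $\gamma_q$ in $\bar\Delta$.
\end{enumerate}
They can be met for each fixed $q$. Indeed, choose a Laurent polynomial $\xi^\flat$ of norm at most $2\varepsilon$, within $\delta_1/2$ of $\xi_{*,q}$. By Hermite interpolation, choose $\beta$ vanishing at the zeros of $\gamma_q$ in the open disc, and such that $(\xi^\flat-t^N\beta)/\gamma_q$ has no pole on the circle. This quotient lies in $W$, and we approximate it by $\xi_1$. Then (1) holds. Condition (2) is clear at the interior zeros, and follows from \eqref{estimate} at the zeros on the circle.

Both conditions are open in $q$ and convex in $(\beta,\xi_1)$. A partition of unity on $Q$ thus gives $\beta\in\W_+$ and $\xi_1\in\Wm$ satisfying them for all $q$. Put $\xi=t^N\beta+\gamma\xi_1$. By (2), the elements $D(\sigma t^N\beta)$ and $\gamma$ of $\W'_+$ have no common zero on $Q\times[0,1]\times\bar\Delta$. This is the maximal ideal space of $\W'_+$, so they generate the unit ideal. Since $D(\sigma\xi)\equiv D(\sigma t^N\beta)\bmod\gamma$, the claim follows.

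\emph{Step 4: lifting to $Y$.} By the claim, $(f,\lambda,\sigma\xi)$ maps $\Spec\Wm'$ into $\{D\ne0\}\cup\{g\ne0\}$. The spray therefore defines a point of $X(\Wm')$. This point has a lift $\tilde f\in Y(\Wm')$, because torsors under vector bundles on affine schemes are trivial. Over $\W'$ the element $D(\sigma\xi)$ is invertible, and $s(\sigma\xi)$ is a second lift. It equals $f$ at $\sigma=0$.

With the notation of \eqref{translate}, put $v=\mathsf d(\tilde f,s(\sigma\xi))\in(\W')^{n'}$. Its restriction to $\sigma=0$ is meromorphic. We can thus approximate $v$ by an element $v'\in(\Wm')^{n'}$ with the same restriction. Then $\mathsf t(\tilde f,v')$ is a meromorphic path starting at $f$, and it is as close as we like to $s(\sigma\xi)$. The required bounds follow from \eqref{estimate}.
\end{proof}

\subsection{A Runge theorem for families of loops}

\begin{lem}\label{local}
For every $r\ge1$ there are $\delta_0,C>0$ with the following property. Let $f\in Y(\Wm)$ and $f^*\in Y(\W)$ satisfy $\|f^*\|\le r$ and $\|f-f^*\|\le\delta_0$. If $l>0$, assume also that $\|f^*-o\|\le\delta_0$. Then there are meromorphic paths from $f$ to points arbitrarily close to $f^*$, which stay within $C\|f-f^*\|$ of $f^*$.
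\end{lem}

\begin{proof}
Along $Y$, the differential $d\Psi$ takes values in $T_Y$. So $d\Psi=\sum_i\theta_i\ell_i$, where the $\ell_i$ are linear forms with coefficients in $R$. Put $\Delta=\|f^*-f\|$, which we may assume nonzero, and put $a_i=\ell_i(f)(f^*-f)$. Taylor's formula for $\Psi$ gives
\[
f^*-f=\Psi(f^*)-\Psi(f)=\sum_ia_i\theta_i(f)+O(\Delta^2),\qquad\|a_i\|=O(\Delta).
\]
All implied constants depend only on $r$.

Apply Lemma~\ref{step}, with the bound $r+1$, to $(\theta_1,a_1),\dots,(\theta_m,a_m)$ in turn, taking $\delta=\Delta^2$. The resulting path stays within $O(\Delta)$ of $f$. Along it the $\theta_i$ change by $O(\Delta)$, so its end point lies within $O(\varepsilon\Delta+\Delta^2)$ of $f^*$.

Choose first $\varepsilon$ and then $\delta_0$ so small that this distance is at most $\Delta/2$ and that the hypotheses of Lemma~\ref{step} hold at each stage. We conclude by repeating the construction finitely many times.
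\end{proof}

\begin{prop}\label{runge}
Let $l=0$. Every path $H$ in $Y(\W)$ starting in $Y(\Wm)$ is a uniform limit of meromorphic paths with the same starting point.
\end{prop}

\begin{proof}
The path $H$ is bounded, which fixes the constants of Lemma~\ref{local}. Let $\delta\le\delta_0/2$, and cut $[0,1]$ into intervals on which $H$ varies by at most $\delta$. Suppose that we have reached a meromorphic point within $\delta$ of the value of $H$ at the beginning of an interval. Lemma~\ref{local} continues the path to a point within $\delta$ of the value at the end of that interval. The path so constructed is within $(2C+1)\delta$ of $H$.
\end{proof}

\subsection{Contracting an almost constant loop}

Approximation alone does not suffice, because two meromorphic loops which are close on the circle may be very different at $t=0$. This is where the variables $\eta$ are used.

\begin{prop}\label{closing}
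Let $l=0$ and $\delta>0$. Every $f\in Y(\Wm)$ close enough to $o$ is joined to $o$ by a meromorphic path staying within $\delta$ of $o$.
\end{prop}

\begin{proof}
Choose an affine map $\varpi\colon\C^n\to\C^d$ with $\varpi(o)=0$, whose restriction to $Y$ is invertible near $o$. Let $\chi$ be its local inverse. Let $\kappa>0$ be small and assume that $\|f-o\|\le\kappa$.

We pass temporarily to $l=d$. The series $\chi(\kappa\eta)$ is a point of $Y(\W)$ within $O(\kappa)$ of $o$. Lemma~\ref{local} gives a meromorphic path $f_\sigma(t,\eta)$, staying within $O(\kappa)$ of $o$, such that $f_0=f$ and
\[
\varpi(f_1)=\kappa\,(\eta+\mathcal E(t,\eta)),\qquad\|\mathcal E\|\le\tfrac14 .
\]
The implied constants are independent of $f$.

We return to $l=0$. Let $\omega$ range over the ball of radius $\frac12$ in $(t\W_+)^d$. The substitution $\eta=\omega$ is a homomorphism which increases neither norms nor pole orders. Since $j2^{1-j}\le1$ for all integers $j\ge1$, the map $\omega\mapsto\mathcal E(t,\omega)$ is $\frac14$-Lipschitz. The projection $[\,\cdot\,]_{>0}$ onto positive powers of $t$ has norm $1$. So the equation
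\[
\omega=-[\mathcal E(t,\omega)]_{>0}
\]
has a solution in our ball.

The meromorphic path $f_\sigma(t,\omega)$ joins $f$ to $f^\sharp=f_1(t,\omega)$. By construction, $\varpi(f^\sharp)$ lies in $\W_-^d$ and has norm at most $\kappa/4$. On the circle $f^\sharp$ takes values near $o$, so $f^\sharp=\chi(\varpi(f^\sharp))$, and this lies in $\W_-^n$. Being also meromorphic, $f^\sharp$ is a polynomial in $t^{-1}$.

Now replace $t^{-1}$ by $\sigma t^{-1}$ and let $\sigma$ go from $1$ to $0$. This is a meromorphic path in $Y$ which does not increase the distance to $o$, and it ends at a family of constant loops. We contract this family to $o$ in the chart $\chi$. All our paths stay within $O(\kappa)$ of $o$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm-equiv})]
As $Y$ is connected, it suffices to treat the homotopy fibre $\Phi$ over $o$. Let $Q$ be a finite polyhedron and take $l=0$. A map $Q\to\Phi$ is a pair $(f,H)$, where $f\in Y(\Wm)$ and $H$ is a path in $Y(\W)$ from $f$ to $o$.

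Approximate $H$ by Proposition~\ref{runge}, and join the end of the approximation to $o$ by Proposition~\ref{closing}. We get a meromorphic path $H'$ from $f$ to $o$. It is as close as we like to the concatenation of $H$ with the constant path at $o$. So $H'$ is homotopic to $H$ relative to the ends, and $(f,H)$ is homotopic to $(f,H')$.

The pairs $(H'(\sigma),H'|_{[\sigma,1]})$ then form a homotopy from $(f,H')$ to the constant map at the base point of $\Phi$. Thus every map from a finite polyhedron to $\Phi$ is homotopic to that constant map.
\end{proof}

\section{Varieties which are not rationally connected}\label{sec-converse}

We now prove the converse.

\begin{thm}\label{thm-converse}
Let $X$ be smooth and projective. If $\cmp_X$ is surjective on $\pi_0$ and on rational homology, then $X$ is rationally connected.
\end{thm}

The obstruction will be a transgressed class. For $\alpha\in H^k(X,\Q)$, let $\tau(\alpha)\in H^{k-1}(\Lambda X,\Q)$ be the integral over $S^1$ of the pullback of $\alpha$ by the evaluation map $\Lambda X\times S^1\to X$.

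\begin{lem}\label{transgression}
If $X$ is smooth, projective and simply connected, then $\tau$ is injective in positive degrees.
\end{lem}

\begin{proof}
Let $(\wedge V,d)$ be the minimal model of $X$. A model of $\Lambda X$ is $\wedge V\otimes\wedge\,\mathsf sV$, where $\mathsf s$ is extended to a derivation of degree $-1$ and $d(\mathsf sv)=-\mathsf s(dv)$. In this model, $\tau$ is induced by $\mathsf s$ up to sign \cite[Ch.~5]{FOT}.

The space $X$ is formal \cite{DGMS}. So $\wedge V$ has a weight grading, preserved by $d$, for which $H^k$ has weight $k$ \cite{HS}. Let $\mathsf e$ be the derivation which multiplies an element by its weight. Let $\iota$ be the odd derivation with $\iota(v)=0$ and $\iota(\mathsf sv)=\mathsf e(v)$. Then $\iota$ anticommutes with $d$, and $\iota\,\mathsf s=\mathsf e$ on $\wedge V$.

Hence $\iota$ sends $\tau(\alpha)$ to $\pm k$ times the pullback of $\alpha$ along the base point map $\Lambda X\to X$. This pullback is injective, since constant loops give a section.
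\end{proof}

Embed $X$ in a projective space. As Jouanolou model we use the variety $Y$ of rank one projectors whose image is a point of $X$. For $f\in\MM Y$, the map $p\circ f$ extends to a holomorphic map $\bar f\colon\Delta\to X$ on the open unit disc.

\begin{lem}\label{bubble}
Let $f_j\to f$ be a convergent sequence in $\MM Y$ with bounded pole order. After passing to a subsequence, there is a set $\Gamma\subset X$, which is a point or a connected finite union of rational curves, containing every limit point of $\bar f_j(t_j)$ for every sequence $t_j\to0$.
\end{lem}

\begin{proof}
Let $N$ bound the pole order. Locally on the punctured disc we can write $f_j=v\otimes w$, where the holomorphic vector $v$ lifts $\bar f_j$. For the Hilbert--Schmidt norm we have $|f_j|=|v|\,|w|\ge1$. So the pullback of the Fubini--Study form is dominated by $dd^c\log|t^Nf_j|^2$.

The subharmonic functions $\log|t^Nf_j|^2$ are uniformly bounded on the circles $|t|=\frac12$ and $|t|=1$. By Jensen's formula, the discs $\bar f_j(\{|t|\le\frac12\})$ have bounded area. The maps $\bar f_j$ converge locally uniformly away from $0$. By Gromov compactness \cite{IS,MS}, a subsequence converges to $\bar f$ with a connected tree of rational curves attached at $0$. We take for $\Gamma$ the image of this tree together with the point $\bar f(0)$.
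\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm-converse})]
Every meromorphic loop bounds a disc in $X$. Surjectivity on $\pi_0$ therefore forces $X$ to be simply connected.

Suppose that $X$ is not rationally connected. Its maximal rationally connected fibration \cite[IV.5]{Ko1} gives a dense open set $X^\circ\subset X$ and a smooth proper surjection $\pi\colon X^\circ\to B$, with $B$ smooth of dimension $k\ge1$. For a very general $b\in B$, every rational curve meeting the fibre $X_b$ is contained in it. Let $\alpha\in H^{2k}(X,\Q)$ be the class of such a fibre. It is nonzero, so $\tau(\alpha)\ne0$ by Lemma~\ref{transgression}. We will show that $\tau(\alpha)$ vanishes on every family $f\colon Q\to\MM Y$ with $Q$ a finite polyhedron. This contradicts surjectivity on homology.

Let $V$ be a relatively compact coordinate ball centred at $b$. We claim that there are a smaller concentric ball $V'$ and a closed disc $\Delta'\subset\Delta$ centred at $0$ such that, for all $q\in Q$,
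\begin{equation}\label{tube}
\bar f_q(\Delta')\cap\pi^{-1}(V')\ne\emptyset\quad\Longrightarrow\quad\bar f_q(\Delta')\subset\pi^{-1}(V).
\end{equation}
Otherwise, let $V'$ and $\Delta'$ shrink to points and apply Lemma~\ref{bubble}. We obtain a connected union of rational curves which meets both $X_b$ and the complement of $\pi^{-1}(V)$. This contradicts the choice of $b$.

Let $\psi\colon X\to S^{2k}=V'\cup\{\infty\}$ be equal to $\pi$ on $\pi^{-1}(V')$ and to $\infty$ elsewhere. The class $\alpha$ is the pullback by $\psi$ of the orientation class. We check that the map $(q,t)\mapsto\psi(\bar f_q(t))$ is continuous on $Q\times\Delta'$.

Only the points $(q,0)$ are in question. Let $(q_j,t_j)\to(q,0)$. By \eqref{tube}, after passing to a subsequence we are in one of two cases.
\begin{itemize}
\item All the discs $\bar f_{q_j}(\Delta')$ avoid $\pi^{-1}(V')$. Then so does $\bar f_q(\Delta')$, and all the values considered are $\infty$.
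\item All these discs lie in $\pi^{-1}(V)$. Then the holomorphic maps $\pi\bar f_{q_j}\colon\Delta'\to\C^k$ converge uniformly on $\partial\Delta'$. By the maximum principle, they converge to $\pi\bar f_q$ uniformly on $\Delta'$.
\end{itemize}
This proves continuity. The pullback of $\alpha$ to $Q\times\partial\Delta'$ thus extends to $Q\times\Delta'$, and its integral along $\partial\Delta'$ is zero. As $\partial\Delta'$ is homotopic to the unit circle in the punctured disc, $\tau(\alpha)$ vanishes on $Q$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{intro-proj})]
A smooth projective rationally connected variety has a very free curve through every point \cite[IV.3.9]{Ko1}, and it is simply connected \cite[Cor.~4.18]{De}. So (i) implies (ii) by Theorem~\ref{intro-open}. Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{thm-converse}.
\end{proof}

\section{Perspectives}

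Our contraction is based at a constant loop. It gives no information on the other components of $\Lambda X$.

\begin{pb}
Under the assumptions of Theorem~\ref{intro-open}, is $\cmp_X$ a weak equivalence even when $X$ is not simply connected?
\end{pb}

For affine varieties we have a sufficient condition but no characterisation. The combs of Section~\ref{sec-sprays} need complete teeth, so they are not available there.

\begin{pb}
Which smooth affine varieties satisfy $X\lt\simeq\Lambda X$? Does this hold for the simply connected hypersurfaces $\{P=1\}\subset\A^{n+1}$, where $P$ is a nonsingular form of degree at most $n$?
\end{pb}

Finally, the higher loop spaces $\LL^e_U(X)$ of \cite{He} parametrise maps from a punctured formal neighbourhood in $\A^e$. Their topological counterpart is the space of maps from $S^{2e-1}$. For $e\ge2$, Hartogs' theorem rules out the density statements on which Section~\ref{sec-approx} rests.

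\begin{pb}
For which smooth projective varieties does $\LL^e_U(X)$ have the homotopy type of $C^0(S^{2e-1},X)$?
\end{pb}

\end{document}
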